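\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\SO}{\mathrm{SO}(3)}
\newcommand{\SU}{\mathrm{SU}(2)}
\newcommand{\Mod}{\mathrm{Mod}_g}
\newcommand{\Teich}{\mathcal{T}_g}
\newcommand{\Mg}{\mathcal{M}_g}
\newcommand{\Mgb}{\overline{\mathcal{M}}_g}
\newcommand{\MF}{\mathcal{MF}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\RT}{\mathrm{RT}}
\newcommand{\Disc}{\mathrm{Disc}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\lra}{\longrightarrow}

\title[Hodge structures and the volume of typical mapping tori]
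{Hodge structures on the $\SO$ modular functors and the volume of typical mapping tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, at the root of unity of the Chen--Yang volume conjecture, a single $\SO$ quantum representation measures the hyperbolic volume of almost every closed fibered $3$-manifold. Fix a genus $g\geq2$ and an odd level $r\geq 5$, and order the pseudo-Anosov conjugacy classes by stretch factor. Along a set of density one, the growth rate of the Reshetikhin--Turaev invariants in cyclic covers, divided by $r\Vol/4\pi$, has a limit. This limit lies between $(1-\frac3r)(1-\frac5r)$ and $\frac65(1-\frac3r)$, so the lower bound is asymptotically the conjectured value. We also show that the volume is asymptotic to $\frac{5\pi}{3}(g-1)$ times the entropy. The proofs compare the Hodge norm on conformal blocks with the renormalized volume.
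\end{abstract}

\maketitle

\section{Introduction}

Godfard constructed Hodge structures on the $\SO$ modular functors, first geometrically in genus $0$ \cite{G1} and then in every genus \cite{G2}. They are trivial at the unitary root of unity. At the other roots the invariant Hermitian form is in general indefinite, and the Hodge structure provides what is missing: a positive definite norm on the space of conformal blocks, for each complex structure on the surface.

In this article we use these norms to compare quantum invariants with hyperbolic volume.

\subsection{Quantum representations and the volume conjecture}

Let $g\geq2$ and let $r\geq5$ be odd. Let $\rho_r$ be the $\SO$ quantum representation of the mapping class group $\Mod$ of the closed surface of genus $g$, at the root of unity $q=A^2=e^{2\pi i/r}$. The trace of $\rho_r(\varphi)$ is, up to a root of unity, the Reshetikhin--Turaev invariant $\RT_r(M_\varphi)$ of the mapping torus. The conjecture of Chen and Yang \cite{CY} predicts that, for $\varphi$ pseudo-Anosov,
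\[
\frac{4\pi}{r}\log|\RT_r(M_\varphi)|\lra \Vol(M_\varphi)\qquad\text{as }r\to\infty .
\]
Both sides can be followed along the cyclic covers $M_{\varphi^k}$. The volume is multiplied by $k$, and the growth of the quantum invariant is
\[
\tau_r(\varphi)=\limsup_{k\to\infty}\frac1k\log|\RT_r(M_{\varphi^k})|,
\]
the logarithm of the spectral radius of $\rho_r(\varphi)$. One therefore expects $\frac{4\pi}{r}\tau_r(\varphi)$ to be close to $\Vol(M_\varphi)$.

\subsection{Typical mapping tori}

Pseudo-Anosov classes correspond to closed Teichm\"uller geodesics in $\Mg$. The geodesic of $\varphi$ has length $\log\Lambda(\varphi)$, where $\Lambda(\varphi)$ is the stretch factor. A set of closed geodesics has \emph{density one} if its proportion among those of length at most $T$ tends to $1$ as $T\to\infty$.

\begin{theorem}[\ref{thm:main}]\label{thm:intro}
For each $g\geq2$ there is a set $\mathcal G$ of closed geodesics of density one with the following property. For every odd $r\geq5$, the ratio $\frac{4\pi}{r}\tau_r(\varphi)/\Vol(M_\varphi)$ converges as $\varphi\to\infty$ in $\mathcal G$, and
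\[
\Big(1-\frac3r\Big)\Big(1-\frac5r\Big)\;\leq\;\lim_{\varphi\in\mathcal G}\ \frac{4\pi}{r}\,\frac{\tau_r(\varphi)}{\Vol(M_\varphi)}\;\leq\;\frac65\Big(1-\frac3r\Big).
\]
\end{theorem}

As $r\to\infty$, this is the lower bound predicted by the volume conjecture, with the exact constant and with an error term independent of the genus. One may replace $\tau_r$ by the invariant of a single cyclic cover of bounded degree (Corollary~\ref{cor:RT}).

Theorem~\ref{thm:intro} does not prove the Chen--Yang conjecture for any individual manifold, because the manifold goes to infinity before the level does. Moreover our upper constant is $6/5$, where we expect $1$.

\subsection{The Hodge norm}

The upper bound holds for every pseudo-Anosov class.

\begin{theorem}[\ref{thm:upper}]
For every pseudo-Anosov $\varphi\in\Mod$ and every odd $r\geq5$, the spectral radius of $\rho_r(\varphi)$ is at most $\Lambda(\varphi)^{(g-1)(r-3)/2}$.
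\end{theorem}

The lower bound comes from a statement on the whole of Teichm\"uller space. Let $N_r(X,Y)$ be the logarithm of the distortion between the Hodge norms at two points $X,Y$, and let $V_R(X,Y)$ be the renormalized volume of the corresponding quasi-Fuchsian manifold. Theorem~\ref{thm:minorant} says that, for generic $X$,
\[
N_r(X,\cdot)\;\geq\;\beta\,V_R(X,\cdot)+\text{a plurisubharmonic function},
\]
with $\beta$ arbitrarily close to $\frac{(r-3)(r-5)}{4\pi r}$. Hence the Hodge norm grows at least as fast as the volume, on average over any holomorphic disk centered at $X$. The plurisubharmonic function is built from the vacuum vector of the $(2,r)$ Virasoro minimal model, whose modular functor is the $\SO$ functor at our root of unity.

\subsection{Volume and entropy}

To put the two bounds on the same scale we compute the volume of a typical mapping torus. This statement involves no quantum topology.

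\begin{theorem}[\ref{thm:volume} and \ref{thm:main}]
As $\varphi\to\infty$ in $\mathcal G$,
\[
\frac{\Vol(M_\varphi)}{\log\Lambda(\varphi)}\lra\frac{5\pi}{3}(g-1).
\]
\end{theorem}

\subsection{Relation to previous works}

\subsubsection*{Works on the volume conjecture}

For closed hyperbolic manifolds, the Chen--Yang conjecture has been proved for particular families of Dehn fillings, starting with Ohtsuki's work on the figure-eight knot \cite{Oh}. Recent examples are long fillings of fundamental shadow link complements \cite{Sh,MWYY}. Detcherry and Kalfagianni bounded the growth from above by a non-sharp multiple of the Gromov norm \cite{DK1}. They also related the conjecture \cite{DK2} to that of Andersen, Masbaum and Ueno \cite{AMU} on the order of $\rho_r(\varphi)$; see \cite{De} for recent progress on the latter. The dynamics of the quantum bundles over Teichm\"uller space is one of the questions raised in \cite[\S2]{AMU}.

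At prime levels, the density theorems of \cite{LW,DGS} and Furstenberg's theorem give positive Lyapunov exponents for random products, but they give no relation with the volume.

\subsubsection*{Works on Hodge structures and Lyapunov exponents}

We use the Hodge structures and Hodge numbers of \cite{G1,G2}. Their characteristic classes at level $5$ were studied by Deroin and March\'e \cite{DM}. The idea of bounding a Lyapunov exponent from below by the degree of a holomorphic subbundle is due to Eskin, Kontsevich, M\"oller and Zorich \cite{EKMZ}, following a conjecture of Yu; see also \cite{DD}. Our upper bound is an Ahlfors--Schwarz argument of a kind familiar for Higgs bundles. The link between central charge near $-\infty$ and hyperbolic geometry is a standard heuristic in physics.

\subsubsection*{Works on volumes of mapping tori}

Kojima and McShane \cite{KM} proved $\Vol(M_\varphi)\leq6\pi(g-1)\log\Lambda(\varphi)$; see also \cite{BB}. Viaggi \cite{Vi} proved a law of large numbers for the volume along random walks, without an explicit constant. Our computation is modeled on the one of Eskin, Kontsevich and Zorich for the Hodge bundle \cite{EKZ}, and uses a relation of Korotkin and Zograf \cite{KZ}. The passage to closed geodesics follows Margulis's counting method, which was brought to moduli space in \cite{EM,Ha}.

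\subsubsection*{Main contributions}

The main new point is that the vacuum vector gives a holomorphic line subsheaf of the quantum bundle whose class is $\frac r8\kappa_1+O(1)$, and that $\kappa_1$ has the renormalized volume as a potential. The constant $r/4\pi$ of the volume conjecture then comes out of a Chern class. No saddle point analysis is needed, and all estimates hold at each fixed level.

\subsection{Outline of the paper}

Section~\ref{sec:functor} recalls the Hodge structure and bounds its length. Section~\ref{sec:main} collects the facts we need from Teichm\"uller theory, states the results, and deduces Theorem~\ref{thm:intro} from them. The upper bound is proved in Section~\ref{sec:upper} and the lower bound in Section~\ref{sec:vacuum}. Section~\ref{sec:volume} computes the average renormalized volume. Section~\ref{sec:closed} treats closed geodesics.

\section{The $\SO$ modular functor and its Hodge structure}\label{sec:functor}

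Throughout, $g\geq2$, $r\geq5$ is odd, and
\[
A=e^{i\pi/r},\qquad m=\frac{(g-1)(r-3)}{2}.
\]

\subsection{The quantum representation}

Let $V$ be the space attached to the closed surface of genus $g$ by the $\SO$ theory of \cite{BHMV} at $A$. The colors are $0,2,\dots,r-3$. The projective representation $\rho_r$ of $\Mod$ on $V$ is defined up to roots of unity and preserves a non-degenerate Hermitian form. Hence its dual is its complex conjugate, which is the representation at $A^{-1}$. In particular $\tau_r(\varphi^{-1})=\tau_r(\varphi)$, and $\tau_r$ does not change if $A$ is replaced by $A^{-1}$.

\begin{lemma}\label{lem:newton}
For all $k\geq1$ we have $\frac1k\log|\RT_r(M_{\varphi^k})|\leq\tau_r(\varphi)+\log\dim V$. For some $k\leq\dim V$ we have $\frac1k\log|\RT_r(M_{\varphi^k})|\geq\tau_r(\varphi)-\log2$.
\end{lemma}

\begin{proof}
The first claim is clear. Suppose $|\mathrm{Tr}\,\rho_r(\varphi)^k|\leq x^k$ for all $k\leq\dim V$. By Newton's identities, the $k$-th elementary symmetric function of the eigenvalues has modulus at most $x^k$. So all eigenvalues have modulus at most $2x$.
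\end{proof}

\subsection{The Hodge structure}

Let $y$ be a variable. Set $w_k=y$ for $k=\frac{r-1}{2}$ and $w_k=1$ otherwise. Define polynomials by
\[
P_0=1,\qquad P_1=x,\qquad P_{k+1}=xP_k-w_kP_{k-1}.
\]
On $\Z[y^{\pm1}][x]/(P_{r-1})$, let $\epsilon$ be the linear form with $\epsilon(P_0)=1$ and $\epsilon(P_k)=0$ for $0<k\leq r-2$. Put $\Omega=\sum_{k=0}^{r-2}P_k^2/\epsilon(P_k^2)$.

\begin{theorem}[Godfard \cite{G1,G2}]\label{thm:godfard}
\leavevmode
\begin{enumerate}
\item The flat bundles of a modular functor are defined on smooth proper Deligne--Mumford stacks whose coarse spaces are the moduli spaces of stable curves. They support polarized complex variations of Hodge structures compatible with gluing. Such a structure given in genus $0$ extends uniquely to all genera.
\item The $\SU$ modular functor with colors $0,\dots,r-2$ and quantum integers $\sin(2\pi n/r)/\sin(2\pi/r)$ has such a structure whose Hodge polynomial $\sum_p\dim(E^p)\,y^p$ on the closed surface of genus $g$ is $\epsilon(\Omega^g)$.
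\end{enumerate}
\end{theorem}

Part (2) is the case $s=r-2$ of the formula in \cite[\S1.5]{G2}, which is deduced there from the geometric construction of \cite{G1}.

\begin{proposition}\label{prop:length}
The flat bundle with fiber $V$ supports a polarized complex variation of Hodge structures whose Hodge degrees lie in $\{0,\dots,m\}$.
\end{proposition}

\begin{proof}
The $\SO$ functor is given in genus $0$ by the even colors of the $\SU$ functor. We restrict the Hodge structure to these colors and extend it to all genera. By gluing, $\epsilon(\Omega^g)$ is a sum of monomials indexed by the admissible colorings of a trivalent graph, and the Hodge polynomial of $V$ is the part coming from even colorings. So it is enough to bound the exponents of $\epsilon(\Omega^g)$.

Let $y>0$. The polynomials $p_k=P_k/\sqrt{w_1\cdots w_k}$ are orthonormal for $\epsilon$. In this basis, multiplication by $x$ is the Jacobi matrix with zero diagonal and off-diagonal entries $\sqrt{w_1},\dots,\sqrt{w_{r-2}}$. Its eigenvalues $x_j$ are simple and satisfy $|x_j|\leq2+\sqrt y$. Gauss quadrature gives $\epsilon(f)=\sum_jf(x_j)/\Omega(x_j)$, so
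\[
\epsilon(\Omega^g)=\sum_j\Omega(x_j)^{g-1}.
\]
The matrix is invariant under $k\mapsto r-2-k$. Hence the eigenvector $(p_k(x_j))_k$ is symmetric or antisymmetric, and $\Omega(x_j)=2\sum_{k\leq(r-3)/2}p_k(x_j)^2$. For these $k$ the polynomial $p_k$ has degree $k$ and does not depend on $y$. Thus $\epsilon(\Omega^g)\leq C(1+y)^m$ for all $y>0$. As the coefficients of $\epsilon(\Omega^g)$ are non-negative, its exponents lie in $[0,m]$.
\end{proof}

\subsection{The Hodge norm}

Over Teichm\"uller space $\Teich$ the flat bundle is trivial. The Hodge metric is then a family of positive definite Hermitian norms $\|\cdot\|_X$ on $V$, for $X\in\Teich$, with two properties.
\begin{description}
\item[(H1)] $\|\rho_r(\varphi)v\|_{\varphi X}=\|v\|_X$.
\item[(H2)] Every point of $\Mgb$ has a neighborhood such that, on each component of its preimage in $\Teich$, the norms $\|\cdot\|_X$ are uniformly equivalent.
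\end{description}
The second property holds because the Hodge metric is continuous on the proper stack.

\begin{definition}
For $X,Y\in\Teich$, set $N_r(X,Y)=\log\max_{v\neq0}\|v\|_Y/\|v\|_X$.
\end{definition}

The polarization is flat and identifies each Hodge norm with its dual norm. So $N_r$ is symmetric, and it is unchanged if $V$ is replaced by its dual. It satisfies the triangle inequality and is invariant under $\Mod$.

\section{Main results}\label{sec:main}

\subsection{The Teichm\"uller flow}

Let $Q^1\Teich$ be the space of holomorphic quadratic differentials of area $1$. We write its points as pairs $\xi=(F^+,F^-)$ of measured foliations with $i(F^+,F^-)=1$. The Teichm\"uller flow is $g_t\xi=(e^tF^+,e^{-t}F^-)$. We denote by $X_t=X_t(\xi)\in\Teich$ the surface underlying $g_t\xi$. The geodesic $t\mapsto X_t$ has unit speed for the Teichm\"uller distance $d_T$.

Let $\xi$ be the differential $Q$. Its Teichm\"uller disk is the holomorphic family $X^z$, $|z|<1$, with Beltrami differential $z\overline Q/|Q|$. The disk is isometric to $|dz|/(1-|z|^2)$. It carries the holomorphic family of differentials
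\[
Q^z=\big(\sqrt Q+z\,\overline{\sqrt Q}\,\big)^2,
\]
of area $1-|z|^2$. As $\theta$ varies, $X_t(e^{i\theta}Q)$ runs uniformly over the circle $|z|=\tanh t$.

Let $\mu$ be the Masur--Veech probability measure on $Q^1\Mg$, and also its lift to $Q^1\Teich$. It is invariant under rotations and is mixing for $g_t$. Almost every differential has simple zeros and filling, uniquely ergodic foliations \cite{Ma,Ve}.

\subsection{Renormalized volume}

Let $V_R(X,Y)$ be the renormalized volume of the quasi-Fuchsian manifold with conformal boundary $\overline X\sqcup Y$, normalized by $V_R(X,X)=0$. It is smooth and invariant under $\Mod$. On $\Mgb$, let $\lambda$ be the Hodge line bundle, $\Delta$ the boundary divisor, and $\kappa=12\lambda-\Delta$ the Deligne pairing $\langle\omega,\omega\rangle$. We use three known facts.
\begin{description}
\item[(V1)] Up to a universal constant, the differential of $V_R(X,\cdot)$ at $Y$ is the real part of the Schwarzian of the quasi-Fuchsian projective structure on $Y$ \cite{TT,KS}. By Nehari's theorem it is uniformly bounded for the Teichm\"uller norm.
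\item[(V2)] There is a continuous Hermitian metric on $\kappa$ over $\Mgb$ such that, for every $X$ and every local non-vanishing holomorphic section $\sigma$ of $\kappa$ on $\Teich$, the function $\log|\sigma|+\frac2\pi V_R(X,\cdot)$ is pluriharmonic.
\item[(V3)] For $\varphi$ pseudo-Anosov, $\frac1nV_R(X,\varphi^nX)\to\Vol(M_\varphi)$ \cite{KM,BB}.
\end{description}
Fact (V2) combines two theorems. Normalize the Weil--Petersson form so that it reads $\sum d\ell_j\wedge d\theta_j$ in Fenchel--Nielsen coordinates. Wolpert \cite{Wo} constructs a continuous metric on $\kappa$ with Chern form $\omega_{WP}/2\pi^2$. On the other hand $4i\,\partial\overline\partial V_R(X,\cdot)=\omega_{WP}$ \cite{TT,KS}.

\subsection{Statements}

\begin{theorem}\label{thm:upper}
For all $X,Y\in\Teich$ we have $N_r(X,Y)\leq m\,d_T(X,Y)$. In particular $\tau_r(\varphi)\leq m\log\Lambda(\varphi)$ for every pseudo-Anosov $\varphi$.
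\end{theorem}

By Kingman's theorem, $N_r(X_0,X_t)/t$ therefore converges, almost everywhere and in $L^1(\mu)$, to a constant $\chi_r\leq m$. This is the top Lyapunov exponent of $\rho_r$ for the Teichm\"uller flow.

\begin{theorem}\label{thm:minorant}
Let $\alpha<\frac{(r-3)(r-5)}{8r}$ be rational. There is a $\Mod$-invariant function $b$ on $\Teich$, finite and continuous outside a proper analytic subset, with the following property. For each $X\in\Teich$ there is a plurisubharmonic function $u_X$ on $\Teich$ with $u_X(X)=b(X)$ and
\[
N_r(X,Y)\geq\frac{2\alpha}{\pi}V_R(X,Y)+u_X(Y)\qquad\text{for all }Y\in\Teich .
\]
\end{theorem}

\begin{theorem}\label{thm:volume}
Let $v=\frac{5\pi}{3}(g-1)$. For all $t\geq0$,
\[
\int V_R(X_0,X_t)\,d\mu=v\log\cosh t .
\]
Moreover $V_R(X_0,X_t)/t\to v$ in $L^1(\mu)$.
\end{theorem}

A primitive closed orbit of $g_t$ in $Q^1\Mg$ determines a pseudo-Anosov class $\varphi$, up to conjugacy and up to finite order classes fixing its axis pointwise. These ambiguities do not affect $\Lambda(\varphi)$, $\Vol(M_\varphi)$ or $\tau_r(\varphi)$. We identify closed geodesics with these orbits.

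\begin{theorem}\label{thm:main}
There is a set $\mathcal G$ of closed geodesics of density one such that, as $\varphi\to\infty$ in $\mathcal G$,
\[
\frac{\Vol(M_\varphi)}{\log\Lambda(\varphi)}\lra v
\qquad\text{and}\qquad
\frac{\tau_r(\varphi)}{\log\Lambda(\varphi)}\lra\chi_r\quad\text{for every odd }r\geq5 .
\]
Moreover
\begin{equation}\label{eq:bounds}
\frac{(r-3)(r-5)}{4\pi r}\,v\;\leq\;\chi_r\;\leq\;m .
\end{equation}
\end{theorem}

Multiplying \eqref{eq:bounds} by $4\pi/(rv)$ gives Theorem~\ref{thm:intro}. With Lemma~\ref{lem:newton} we also get the following.

\begin{corollary}\label{cor:RT}
Fix $r$ and $\varepsilon>0$. For all but finitely many $\varphi\in\mathcal G$, the manifold $M_\varphi$ has a cyclic cover $M$ of degree at most $\dim V$ with
\[
\Big(1-\frac3r\Big)\Big(1-\frac5r\Big)-\varepsilon\;\leq\;\frac{4\pi}{r}\,\frac{\log|\RT_r(M)|}{\Vol(M)}\;\leq\;\frac65\Big(1-\frac3r\Big)+\varepsilon .
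\]
\end{corollary}

The convergence statements of Theorem~\ref{thm:main} are proved in Section~\ref{sec:closed}. The bounds follow at once from the other three theorems.

\begin{proof}[Proof of \eqref{eq:bounds}]
The upper bound was noted above. Take $\alpha$ and $b$ as in Theorem~\ref{thm:minorant}. For $C$ large, the set $K=\{\xi:\ b(X_0(\xi))\geq-C\}\subset Q^1\Mg$ has positive measure, and it is invariant under rotations. For $\xi\in K$, the function $z\mapsto u_{X_0}(X^z)$ is subharmonic, so its mean on the circle $|z|=\tanh t$ is at least $-C$. Hence
\[
\int_K\Big(N_r(X_0,X_t)-\frac{2\alpha}{\pi}V_R(X_0,X_t)\Big)\,d\mu\geq-C\mu(K).
\]
Divide by $t$ and let $t\to\infty$. Both terms converge in $L^1$, and we get $\chi_r\geq\frac{2\alpha}{\pi}v$. Now let $\alpha$ tend to $\frac{(r-3)(r-5)}{8r}$.
\end{proof}

\section{The upper bound: proof of Theorem~\ref{thm:upper}}\label{sec:upper}

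Any two points of $\Teich$ lie on a Teichm\"uller disk, so we work on the unit disk. By Proposition~\ref{prop:length}, the bundle is an orthogonal sum $E_0\oplus\dots\oplus E_m$ of Hermitian holomorphic bundles, and the flat connection is
\[
\nabla=D+\Theta\,dz+\Theta^*d\bar z .
\]
Here $D$ is the Chern connection, and $\Theta$ is the sum of holomorphic maps $\Theta_k:E_{k-1}\to E_k$. Flatness says that $D$ has curvature $R\,dz\wedge d\bar z$ with $R=\Theta^*\Theta-\Theta\Theta^*$.

\begin{lemma}\label{lem:schwarz}
For $1\leq k\leq m$, the operator norm of $\Theta_k$ satisfies
\[
\|\Theta_k\|^2\leq\frac{k(m+1-k)}{(1-|z|^2)^2}.
\]
\end{lemma}

\begin{proof}
Put $a_k=\|\Theta_k\|^2$, $c_k=k(m+1-k)$ and $a_0=a_{m+1}=0$. Then $2c_k-c_{k-1}-c_{k+1}=2$. For $s<1$, let $\varrho=s^2/(s^2-|z|^2)^2$, so that $\partial_z\partial_{\bar z}\log\varrho=2\varrho$. Let $M$ be the maximum of $a_k/(c_k\varrho)$ over all $k$ and all $|z|<s$. It is enough to show that $M\leq1$ and to let $s\to1$.

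Assume $M>1$. The maximum is attained at some $k$ and some interior point $z_0$. Choose unit vectors $e\in E_{k-1}$ and $f\in E_k$ at $z_0$ with $\Theta_ke=\sqrt{a_k}\,f$ and $\Theta_k^*f=\sqrt{a_k}\,e$. Extend $e$, and the covector $f^\vee$ dual to $f$, to holomorphic sections whose covariant derivatives vanish at $z_0$. The function
\[
\phi=\log|f^\vee(\Theta_ke)|^2-\log|e|^2-\log|f^\vee|^2
\]
is at most $\log a_k$, with equality at $z_0$. Its first term is harmonic. So at $z_0$,
\begin{align*}
\partial_z\partial_{\bar z}\phi&=\langle Re,e\rangle-\langle Rf,f\rangle\\
&=|\Theta_ke|^2-|\Theta_{k-1}^*e|^2-|\Theta_{k+1}f|^2+|\Theta_k^*f|^2\\
&\geq2a_k-a_{k-1}-a_{k+1}\;\geq\;2M\varrho .
\end{align*}
But $\phi-\log\varrho$ has a local maximum at $z_0$, which forces $\partial_z\partial_{\bar z}\phi\leq2\varrho$. This is a contradiction.
\end{proof}

Let $u$ be a flat section and $z(t)$ a path of unit speed. Then $|\frac{d}{dt}\log\|u\||$ is at most the norm of $\Theta\dot z+\Theta^*\overline{\dot z}$. By Lemma~\ref{lem:schwarz}, this is at most the norm of the Jacobi matrix with zero diagonal and off-diagonal entries $\sqrt{k(m+1-k)}$. That matrix is the action of $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)\in\mathfrak{sl}_2$ on $\mathrm{Sym}^m\C^2$, and has norm $m$. Hence $N_r\leq m\,d_T$.

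For $X$ on the axis of $\varphi$ we have $d_T(X,\varphi X)=\log\Lambda(\varphi)$. By (H1), the operator norm of $\rho_r(\varphi)$ for $\|\cdot\|_X$ is then at most $\Lambda(\varphi)^m$. \qed

\section{The vacuum line and the lower bound}\label{sec:vacuum}

\subsection{The $(2,r)$ minimal model}

Set
\[
c=1-\frac{3(r-2)^2}{r},\qquad h_a=-\frac{a(r-2-a)}{2r}\quad(0\leq a\leq r-2).
\]
The smallest of the $h_a$ is $h=-\frac{(r-1)(r-3)}{8r}$, and
\begin{equation}\label{eq:ceff}
c-24h=\frac{r-3}{r}.
\end{equation}
The simple Virasoro vertex operator algebra of central charge $c$ is strongly rational. Its simple modules are $M_a\simeq M_{r-2-a}$, of conformal weight $h_a$, and $M_0$ is the vacuum module. They are self-dual, and $M_1\otimes M_a\simeq M_{a-1}\oplus M_{a+1}$ with $M_{-1}=M_{r-1}=0$ \cite{Wa}. We use the following general results, stated for this algebra.

\begin{theorem}[\cite{DGT1,DGT2,DW}]\label{thm:blocks}
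\leavevmode
\begin{enumerate}
\item The coinvariants of the vacuum module form a vector bundle $\mathbb V$ on $\Mgb$ which satisfies factorization at nodal curves. The class of the vacuum vector is a global section of $\mathbb V$. The twisted bundle $\mathbb V\otimes\lambda^{-c/2}$ has a flat connection with logarithmic poles along $\Delta$.
\item (Sewing.) Near a stable curve with $k$ nodes, let $q_1\cdots q_k=0$ be a local equation of $\Delta$, and trivialize $\lambda$. The value of a flat conformal block on a holomorphic section of $\mathbb V$ is a finite sum of holomorphic functions multiplied by monomials $q_1^{h_{a_1}}\cdots q_k^{h_{a_k}}$.
\item The conformal blocks form the modular functor of a modular category $\mathcal C$. Its simple objects and fusion rules are those above, and its twists are $e^{2\pi ih_a}$.
\end{enumerate}
\end{theorem}

Parts (1) and (2) are from \cite{DGT1,DGT2} and go back, for minimal models, to Beilinson, Feigin and Mazur. Part (3) is from \cite{DW}. The next lemma is well known to experts. We prove it in order to fix the root of unity.

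\begin{lemma}\label{lem:category}
The monodromy of $\mathbb V\otimes\lambda^{-c/2}$ is $\rho_r$ or its dual, up to scalars of modulus $1$.
\end{lemma}

\begin{proof}
The twists are $\theta_a=e^{2\pi ih_a}=(-1)^aA^{a(a+2)}$. The object $M_1$ is self-dual, and $\mathrm{End}(M_1\otimes M_1)$ is spanned by the identity and by $e=\mathrm{coev}\circ\mathrm{ev}$. Naturality of the braiding forces it to be $B\cdot\mathrm{id}+B^{-1}e$ for some $B\in\C^\times$, with loop value $-B^2-B^{-2}$. So there is a braided functor to $\mathcal C$ from the Temperley--Lieb category with parameter $B$. The square of the braiding acts on $M_2\subset M_1\otimes M_1$ by $B^2$, and also by $\theta_2/\theta_1^2=A^2$. Hence $B=\pm A$. The sign has no effect on the even part of the Temperley--Lieb category.

By the fusion rules and induction on $a$, the Jones--Wenzl projector $f_a$ is sent to $M_a$ for $a\leq r-2$, and $f_{r-1}$ is sent to $0$. As $f_{r-1}$ generates the negligible ideal \cite{GW}, the functor factors through the semisimple quotient. It maps the even simple objects bijectively to the simple objects of $\mathcal C$ and respects their twists. So $\mathcal C$ is the $\SO$ modular category at $A$, and the projective representations agree by Theorem~\ref{thm:blocks}(3). Depending on orientation conventions, one obtains $\rho_r$ or its dual.

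The two linear lifts differ by a character of a central extension of $\Mod$. The center acts in both by roots of unity, because $c$ is rational. So the modulus of this character factors through $\Mod$, which has finite abelianization. Hence the modulus is $1$.
\end{proof}

Since $N_r$ does not distinguish $V$ from its dual, we identify $\mathbb V\otimes\lambda^{-c/2}$ over $\Teich$ with the trivial flat bundle with fiber $V$.

\subsection{The vacuum line}

Consider the $\Q$-line bundle
\[
L=-\frac c2\,\lambda+h\,\Delta
\]
on $\Mgb$. A metric on $L$ means a metric on a power of $L$. On $\Teich$, which is contractible and Stein, $L$ is a trivial line bundle. The vacuum section of $\mathbb V$ is a holomorphic map $s:L\to V$ over $\Teich$. For any continuous metric on $L$ over $\Mgb$, let $\|s\|(Y)$ be the norm of $s$ at $Y$, computed with the Hodge norm $\|\cdot\|_Y$. This function is $\Mod$-invariant by (H1) and Lemma~\ref{lem:category}.

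\begin{proposition}\label{prop:vacuum}
The map $s$ is not identically zero, and $\|s\|$ is bounded.
\end{proposition}

\begin{proof}
Consider an irreducible rational curve with $g$ nodes. Under factorization, the component of the vacuum section with all nodes labeled by $M_0$ is the vacuum class on $\mathbb P^1$, which is not zero. So $s\neq0$.

Near a point of $\Mgb$, let $\sigma$ be a frame of $\lambda$. Then $\sigma^{-c/2}(q_1\cdots q_k)^{-h}$ is a frame of $L$. By Theorem~\ref{thm:blocks}(2), the flat coordinates of its image under $s$ are sums of holomorphic functions multiplied by $\prod_jq_j^{h_{a_j}-h}$. They are bounded, since $h_a\geq h$. By (H2), $\|s\|$ is bounded near that point. We conclude by compactness of $\Mgb$.
\end{proof}

\begin{proposition}\label{prop:ample}
If $\alpha<\frac{(r-3)(r-5)}{8r}$, then $L-\alpha\kappa$ is ample.
\end{proposition}

\begin{proof}
By \eqref{eq:ceff} and $\kappa=12\lambda-\Delta$,
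\[
L=|h|\,\kappa-\frac{r-3}{2r}\,\lambda,\qquad\text{so}\qquad
L-\alpha\kappa=\Big(12(|h|-\alpha)-\frac{r-3}{2r}\Big)\lambda-(|h|-\alpha)\Delta .
\]
By Cornalba and Harris \cite{CH}, $a\lambda-\Delta$ is ample for $a>11$. So $L-\alpha\kappa$ is ample as soon as $|h|-\alpha>\frac{r-3}{2r}$. Finally $|h|-\frac{r-3}{2r}=\frac{(r-3)(r-5)}{8r}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:minorant}}

Give $L-\alpha\kappa$ a Fubini--Study metric, using Proposition~\ref{prop:ample}, and give $\kappa$ the metric of (V2). This defines a continuous metric on $L$ over $\Mgb$. Let $e$ be a holomorphic frame of $L$ on $\Teich$. For every $X$, the function
\[
-\log|e|-\frac{2\alpha}{\pi}V_R(X,\cdot)
\]
is plurisubharmonic. Indeed, by (V2) it is a potential of the Fubini--Study form.

Let $\tilde s=s(e)$, a holomorphic map $\Teich\to V$, and let $S=\sup\|s\|$. By Proposition~\ref{prop:vacuum}, $0<S<\infty$. Define
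\[
u_X(Y)=\log\|\tilde s(Y)\|_X-\log|e(Y)|-\frac{2\alpha}{\pi}V_R(X,Y)-\log S .
\]
The first term is plurisubharmonic in $Y$, because the norm $\|\cdot\|_X$ is fixed. So $u_X$ is plurisubharmonic. Its value at $X$ is $b(X)=\log(\|s\|(X)/S)$, which is invariant, and is finite and continuous away from the zeros of $s$. Finally $\|\tilde s(Y)\|_Y\leq S|e(Y)|$. If $\tilde s(Y)\neq 0$, the symmetry of $N_r$ gives
\[
N_r(X,Y)\geq\log\frac{\|\tilde s(Y)\|_X}{\|\tilde s(Y)\|_Y}\geq\frac{2\alpha}{\pi}V_R(X,Y)+u_X(Y).
\]
If $\tilde s(Y)=0$, then $u_X(Y)=-\infty$ and there is nothing to prove. \qed

\section{Renormalized volume along Teichm\"uller geodesics}\label{sec:volume}

In this section we prove Theorem~\ref{thm:volume}.

\subsection{The discriminant}

Let $\mathbb E=\pi_*\omega^{\otimes2}$ be the bundle of quadratic differentials on $\Mgb$, and let $n=10(g-1)$. The following is a form of a relation of Korotkin and Zograf \cite{KZ}.

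\begin{lemma}\label{lem:disc}
There is a holomorphic map $\Disc:\mathbb E\to\kappa^{\otimes6}$ over $\Mgb$ which is a non-zero homogeneous polynomial of degree $n$ on each fiber. It does not vanish at differentials with simple zeros on smooth curves.
\end{lemma}

\begin{proof}
The differentials that vanish on a component of the curve form a subset of codimension at least $2$ in the total space of $\mathbb E$. Away from it, the zero scheme $Z$ of $Q$ is finite and flat over the base. The derivative of $Q$ is a section of $\omega^{\otimes3}|_Z$. Its norm is a section of
\[
\mathrm{Nm}_Z(\omega^{\otimes3})\simeq\langle\omega^{\otimes2},\omega^{\otimes3}\rangle=\kappa^{\otimes6},
\]
and extends to all of $\mathbb E$ by Hartogs' theorem. If $Q$ is multiplied by $a$, the norm is multiplied by $a^{4g-4}$ and the isomorphism by $a^{6g-6}$. So the degree is $n$. The section is non-zero when $Q$ has simple zeros, all away from the nodes. Such a $Q$ exists on every stable curve, since $\omega^{\otimes2}$ is ample and globally generated.
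\end{proof}

For $\xi=Q$ of area $1$, set $\Phi(\xi)=\log|\Disc(Q)|$, using the metric of (V2). This function is invariant under $\Mod$ and under rotations.

\begin{lemma}\label{lem:integrable}
The function $\Phi$ is in $L^1(\mu)$.
\end{lemma}

\begin{proof}
Fix a continuous norm $|\cdot|$ on $\mathbb E$ over $\Mgb$. Write $\|Q\|_1$ for the area and $\mathrm{sys}(X)$ for the hyperbolic systole. A plumbing annulus $|q_j|<|z|<1$ contributes at most $C|Q|\log(1/|q_j|)$ to the area, and $\log(1/|q_j|)\leq C/\mathrm{sys}(X)$. Hence
\[
C^{-1}|Q|\leq\|Q\|_1\leq C|Q|/\mathrm{sys}(X).
\]
The first inequality shows that $\Phi$ is bounded above.

Period coordinates are Darboux coordinates for the canonical symplectic form of $T^*\Mg$ \cite{BKN}. So the conditional measure of $\mu$ over $X$ is the radial projection of Lebesgue measure on the convex body $K_X=\{\|Q\|_1\leq1\}$. The mean of $\Phi$ over this fiber is therefore at least the mean of $\log|\Disc|$ over $K_X$.

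For a polynomial of given degree in a given number of variables, the mean of $\log|P|$ on a convex body is at least $\log\sup|P|-C$. This holds for the ball by compactness, and then for all convex bodies by John's theorem. Now $K_X$ contains the $|\cdot|$-ball of radius $\mathrm{sys}(X)/C$. On the unit $|\cdot|$-ball, $\sup|\Disc|$ is bounded below uniformly on $\Mgb$, by Lemma~\ref{lem:disc}. So the mean of $\Phi$ over the fiber is at least $n\log\mathrm{sys}(X)-C$.

Let $l(\xi)$ be the length of the shortest saddle connection. Comparing flat, extremal and hyperbolic lengths gives $l^2\leq C\,\mathrm{sys}$. Also $\mu(l<\varepsilon)=O(\varepsilon^2)$ \cite{MS}. So $\log\mathrm{sys}$ is integrable, and the lemma follows.
\end{proof}

Let $\xi$ have simple zeros. Then $\Disc(Q^z)$ is a non-vanishing holomorphic section of $\kappa^{\otimes6}$ on the Teichm\"uller disk of $\xi$. By (V2), the function
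\[
\log|\Disc(Q^z)|+\frac{12}{\pi}V_R(X_0,X^z)
\]
is harmonic in $z$. On the circle $|z|=\tanh t$, the differential $Q^z$ has area $\cosh^{-2}t$. The mean value property gives
\[
\frac1{2\pi}\int_0^{2\pi}\Big(\Phi\big(g_te^{i\theta}\xi\big)+\frac{12}{\pi}V_R\big(X_0,X_t(e^{i\theta}\xi)\big)\Big)d\theta-2n\log\cosh t=\Phi(\xi).
\]
Integrate against $\mu$. By Lemma~\ref{lem:integrable} and the invariance of $\mu$, the terms in $\Phi$ cancel. We obtain
\begin{equation}\label{eq:mean}
\int V_R(X_0,X_t)\,d\mu=\frac{\pi n}{6}\log\cosh t=v\log\cosh t .
\end{equation}

\subsection{The volume as a Birkhoff integral}

For $s\geq0$, put
\[
f_s(\xi)=\frac{d}{dt}\Big|_{t=0}V_R(X_{-s},X_t).
\]
By (V1), these functions are uniformly bounded. They are continuous on $Q^1\Mg$.

\begin{lemma}\label{lem:bers}
Assume that $F^-(\xi)$ is filling and uniquely ergodic. There is a number $f(\xi)$ such that $f_{s_j}(\xi_j)\to f(\xi)$ whenever $\xi_j\to\xi$ and $s_j\to\infty$.
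\end{lemma}

\begin{proof}
Let $Z_j=X_{-s_j}(\xi_j)$ and $Y_j=X_0(\xi_j)$. Choose a curve $\gamma_j$ of bounded hyperbolic length on $Z_j$. Its length for the flat metric $g_{-s_j}\xi_j$ is also bounded, so $i(\gamma_j,F^-(\xi_j))\leq Ce^{-s_j}$. The flat length of $\gamma_j$ for $\xi_j$ is bounded below. Hence every projective limit of $(\gamma_j)$ has zero intersection with $F^-(\xi)$. By unique ergodicity, $\varepsilon_j\gamma_j\to F^-(\xi)$ for suitable $\varepsilon_j$, and $\varepsilon_j\to0$ because the limit is not a curve.

By Nehari's bound, the quasi-Fuchsian projective structures on $Y_j$ defined by $(Z_j,Y_j)$ subconverge. Any limit gives a Kleinian surface group in the closure of the Bers slice of $X_0(\xi)$. By Bers' inequality, $\gamma_j$ has bounded length in the $j$-th manifold. By continuity of the length function \cite{Br}, $F^-(\xi)$ has length zero in the limit. So its support is the ending lamination of the other end. The ending lamination theorem \cite{BCM} shows that the limit depends only on $\xi$. Hence the Schwarzians converge, and we conclude by (V1).
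\end{proof}

We have
\[
V_R(X_0,X_t)=\int_0^tf_s(g_s\xi)\,ds,
\]
and $f_s\to f$ in $L^1(\mu)$ by dominated convergence. By the ergodic theorem, $V_R(X_0,X_t)/t$ converges in $L^1(\mu)$ to $\int f\,d\mu$. By \eqref{eq:mean},
\begin{equation}\label{eq:intf}
\int f\,d\mu=v .
\end{equation}
This proves Theorem~\ref{thm:volume}. \qed

\begin{lemma}\label{lem:periodic}
Let $\xi$ lie on the axis of a pseudo-Anosov class $\varphi$, with $g_\ell\xi=\varphi\xi$ and $\ell>0$. Then $\Vol(M_\varphi)=\int_0^\ell f(g_s\xi)\,ds$.
\end{lemma}

\begin{proof}
The foliations of $\varphi$ are filling and uniquely ergodic, so $f$ is defined on the axis. By invariance of $V_R$,
\[
V_R(X_0,\varphi^{k+1}X_0)-V_R(X_0,\varphi^kX_0)=V_R(X_{-k\ell},X_\ell)-V_R(X_{-k\ell},X_0).
\]
The right-hand side is $\int_0^\ell f_{k\ell+s}(g_s\xi)\,ds$, which tends to $\int_0^\ell f(g_s\xi)\,ds$ as $k\to\infty$. Take Ces\`aro means and apply (V3).
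\end{proof}

\section{Closed geodesics: proof of Theorem~\ref{thm:main}}\label{sec:closed}

Let $d=6g-6$, and let $\mathcal P(T)$ be the set of closed geodesics of length at most $T$. A sequence indexed by closed geodesics \emph{converges in density} if, for each $\varepsilon>0$, it is within $\varepsilon$ of its limit on a set of density one. By a diagonal argument, countably many sequences that converge in density converge along a common set of density one. So it is enough to prove convergence in density, separately for the volume and for each $r$.

\subsection{Equidistribution}

\begin{theorem}[Eskin--Mirzakhani \cite{EM}, Hamenst\"adt \cite{Ha}]\label{thm:count}
As $T\to\infty$, we have $|\mathcal P(T)|\sim e^{dT}/(dT)$. The sum over $\mathcal P(T)$ of the arc length measures, multiplied by $de^{-dT}$, converges weakly to $\mu$.
\end{theorem}

In particular almost all geodesics in $\mathcal P(T)$ have length $(1+o(1))T$. Let $\nu_\gamma$ be the normalized arc length measure on the closed geodesic $\gamma$.

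\begin{lemma}\label{lem:equi}
The measures $\nu_\gamma$ converge weakly to $\mu$ along a set of density one.
\end{lemma}

\begin{proof}
Let $\psi$ be continuous with compact support, and let $\psi_R$ be its average along the flow over time $R$. Then $|\nu_\gamma(\psi)-\mu(\psi)|\leq\nu_\gamma(|\psi_R-\mu(\psi)|)$. By Theorem~\ref{thm:count}, where no mass escapes, the mean of the right-hand side over $\mathcal P(T)$ tends to $\int|\psi_R-\mu(\psi)|\,d\mu$. This is small for large $R$, by ergodicity. So $\nu_\gamma(\psi)$ converges in density to $\mu(\psi)$. Apply this to a countable dense family of functions $\psi$.
\end{proof}

\subsection{Volumes}

Let $f^*(\xi)$ and $f_*(\xi)$ be the upper and lower limits of $f_s(\xi')$ as $\xi'\to\xi$ and $s\to\infty$. These are bounded functions, upper and lower semicontinuous respectively. By Lemma~\ref{lem:bers}, both equal $f$ almost everywhere and on every closed geodesic. So $\nu_\gamma(f)\to\int f\,d\mu$ along the set of Lemma~\ref{lem:equi}. By Lemma~\ref{lem:periodic} and \eqref{eq:intf}, this says that $\Vol(M_\varphi)/\log\Lambda(\varphi)\to v$.

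\subsection{Spectral radii}

Equidistribution alone does not bound a spectral radius from below, so we count the exceptional geodesics directly.

Fix $r$. Oseledets' theorem applies by Theorem~\ref{thm:upper}. For almost every $\xi$ it gives a splitting $V=E(\xi)\oplus S(\xi)$, invariant under $g_t$ and equivariant under $\Mod$. Here $E(\xi)$ has exponent $\chi_r$, and $S(\xi)$, possibly zero, is the sum of the other Oseledets spaces. Fix $\varepsilon>0$ such that all other exponents are less than $\chi_r-2\varepsilon$. Let $\mathcal A_t$ be the set of $\xi$ such that
\[
e^{(\chi_r-\varepsilon)t}\leq\frac{\|u\|_{X_t}}{\|u\|_{X_0}}\leq e^{(\chi_r+\varepsilon)t}\ \text{ on }E(\xi),
\qquad
\frac{\|u\|_{X_t}}{\|u\|_{X_0}}\leq e^{(\chi_r-2\varepsilon)t}\ \text{ on }S(\xi).
\]
Then $\mu(\mathcal A_t)\to1$. Call $\varphi$ \emph{exceptional} if $|\tau_r(\varphi)/\log\Lambda(\varphi)-\chi_r|>2\varepsilon$. We must show that the exceptional geodesics have density zero.

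\subsubsection{A family of boxes}

Let $\xi_0=(F_0^+,F_0^-)$ be a $\mu$-generic point. Its stabilizer is trivial, except for the hyperelliptic involution when $g=2$. This involution only changes our counts by a factor $2$, and we ignore it. The foliations $F_0^\pm$ lie inside linear train track charts of $\MF$. Let $U^\pm_\delta$ be the Euclidean balls of radius $\delta$ around them, and let $B_\delta$ be the set of pairs of area $1$ in $U_\delta^+\times U_\delta^-$. For small $\delta$, the translates of $B_\delta$ under $\Mod$ are disjoint. Below, the constants $C$ and $C_0$ may depend on $\xi_0$, $r$ and $\varepsilon$, but not on $\delta$, $t$ or $T$.

Let $\nu$ be the Thurston measure on $\MF$. It is $\Mod$-invariant, homogeneous of degree $d$, and Lebesgue in the charts. The measure $\mu$ is a multiple of the cone measure of $\nu\times\nu$. The intersection number is Lipschitz in the charts \cite{Re}. It follows that
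\[
C^{-1}\delta^{2d-1}\leq\mu(B_\delta)\leq C\delta^{2d-1},
\]
and that a geodesic of $Q^1\Teich$ spends time at most $C\delta$ in $B_\delta$.

Let $\mathcal U$ be the set of $\xi$ such that $E(\xi)$ and $S(\xi)$ are within $\eta$ of $E(\xi_0)$ and $S(\xi_0)$. The small number $\eta$ is fixed in the next lemma. Since $\xi_0$ is generic, Lebesgue's differentiation theorem gives, for every $\eta>0$,
\begin{equation}\label{eq:density}
\mu(B_\delta\setminus\mathcal U)=o(\delta^{2d-1})\qquad\text{as }\delta\to0 .
\end{equation}

\begin{lemma}\label{lem:cone}
For $\eta$ small enough, the following holds for all small $\delta$ and all large $t$. If $\xi\in B_\delta\cap\mathcal U\cap\mathcal A_t$ and $\xi'=\varphi^{-1}g_t\xi\in B_\delta\cap\mathcal U$, then $|\tau_r(\varphi)-\chi_rt|\leq\varepsilon t+C$.
\end{lemma}

\begin{proof}
Let $P=\rho_r(\varphi)^{-1}$. It maps $E(\xi)$ to $E(\xi')$ and $S(\xi)$ to $S(\xi')$. By (H1), $\|Pu\|_{X_0(\xi')}=\|u\|_{X_t(\xi)}$. The Hodge norms over $B_\delta$ are uniformly equivalent to the one at $\xi_0$, which we now use.

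Choose $J$ and $J'$ close to the identity, carrying the splitting at $\xi_0$ to those at $\xi$ and $\xi'$. Then $P=J'P_0J^{-1}$, where $P_0$ preserves the splitting at $\xi_0$. Up to bounded factors, $P_0$ satisfies the estimates defining $\mathcal A_t$. In particular $\|P\|\leq Ce^{(\chi_r+\varepsilon)t}$.

The map $P$ is conjugate to $P_0J^{-1}J'$. For $\eta$ small, $J^{-1}J'$ sends the cone $\{\|u_S\|\leq\|u_E\|\}$ into $\{\|u_S\|\leq2\|u_E\|\}$. For $t$ large, $P_0$ sends the second cone into the first. So $P_0J^{-1}J'$ preserves the first cone, and expands its vectors by at least $C^{-1}e^{(\chi_r-\varepsilon)t}$. This bounds the spectral radius of $P$ from below. Finally $\tau_r(\varphi^{-1})=\tau_r(\varphi)$.
\end{proof}

\subsubsection{The measure carried by a closed geodesic}

For $\varepsilon'>0$, let $O\subset B_\delta$ be the set of $(F^+,F^-)$ with the following property. For both choices of sign, every $G\in\MF$ with $i(G,F^\pm)\leq\varepsilon'$ and $i(G,F^\mp)=1$ is at distance less than $\delta$ from $F^\pm$. The set $O$ is relatively open. A point with filling, uniquely ergodic foliations belongs to $O$ once $\varepsilon'$ is small. For each $\delta$ we choose $\varepsilon'$ so that $\mu(O)\geq\frac12\mu(B_\delta)$.

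\begin{lemma}\label{lem:tube}
There is $C_0\geq1$ such that the following holds for small $\delta$ and for $t$ large in terms of $\delta$. Suppose that $\xi_1\in O$ and $g_\ell\xi_1=\varphi\xi_1$, with $t-\delta<\ell\leq t$. Then the set
\[
W_\varphi=\{\xi\in B_{C_0\delta}:\ \varphi^{-1}g_t\xi\in B_{C_0\delta}\}
\]
has measure at least $C^{-1}e^{-dt}\delta^{2d-1}$.
\end{lemma}

\begin{proof}
Write $\xi_1=(F_1^+,F_1^-)$, so that $\varphi F_1^\pm=e^{\pm\ell}F_1^\pm$. For $F\in U^+_\delta$, the foliation $G=e^{-\ell}\varphi F$ satisfies
\[
i(G,F_1^+)=e^{-2\ell}\,i(F,F_1^+),\qquad i(G,F_1^-)=i(F,F_1^-)=1+O(\delta).
\]
As $\xi_1\in O$, for large $t$ the foliation $G$ is within $C\delta$ of $F_0^+$. Thus $e^{-t}\varphi U^+_\delta\subset U^+_{C\delta}$. In the same way $e^{-t}\varphi^{-1}U^-_\delta\subset U^-_{C\delta}$.

Consider $W=(e^{-t}\varphi U_\delta^+)\times U_\delta^-$. It lies in $U^+_{C\delta}\times U^-_{C\delta}$, and so does
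\[
\varphi^{-1}g_tW=U_\delta^+\times(e^{-t}\varphi^{-1}U_\delta^-).
\]
We have $(\nu\times\nu)(W)\geq C^{-1}e^{-dt}\delta^{2d}$, and the area is $1+O(\delta)$ on $W$. So rescaling $W$ to area $1$ gives a subset of $W_\varphi$, for a suitable $C_0$, of measure at least $C^{-1}e^{-dt}\delta^{2d-1}$.
\end{proof}

\subsubsection{Counting}

Put $B=B_{C_0\delta}$. Let $\mathcal Y_t$ be the set of $\xi\in B$ such that $\varphi^{-1}g_t\xi\in B$ for some $\varphi\in\Mod$, and such that $\xi\notin\mathcal U\cap\mathcal A_t$ or $\varphi^{-1}g_t\xi\notin\mathcal U$. We use mixing, the convergence $\mu(\mathcal A_t)\to1$, and \eqref{eq:density}. They give a function $p(\delta)>0$, tending to $0$ with $\delta$, such that
\[
\mu(\mathcal Y_t)\leq p(\delta)\,\delta^{2(2d-1)}\qquad\text{for all large }t .
\]

Let $t$ be large, and let $\varphi$ be as in Lemma~\ref{lem:tube} and exceptional. Then $W_\varphi\subset\mathcal Y_t$ by Lemma~\ref{lem:cone}. The sets $W_\varphi$ are disjoint for distinct $\varphi$. So the number of such $\varphi$ is at most $Cp(\delta)e^{dt}\delta^{2d-1}$, and the axis of each spends time at most $C\delta$ in $O$.

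The time that a closed geodesic spends in the image of $O$ is the sum of the times that its lifts spend in $O$. Sum over $t\in\delta\Z$ up to $T+\delta$, using $\sum e^{dt}\leq Ce^{dT}/\delta$. For large $T$, the exceptional geodesics of $\mathcal P(T)$ together spend time at most
\[
C\,p(\delta)\,\delta^{2d-1}e^{dT}
\]
in the image of $O$.

On the other hand, by Lemma~\ref{lem:equi}, all but $o(e^{dT}/T)$ geodesics of $\mathcal P(T)$ spend time at least $\frac14\mu(O)T\geq C^{-1}\delta^{2d-1}T$ there. So $\mathcal P(T)$ contains at most $(Cp(\delta)+o(1))e^{dT}/T$ exceptional geodesics. By Theorem~\ref{thm:count}, their upper density is at most $Cp(\delta)$. Letting $\delta\to0$ shows that it is zero. This completes the proof of Theorem~\ref{thm:main}. \qed

\end{document}
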